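\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, esint, hyperref}
\usepackage{times}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bG}{\mathbf{\Gamma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\partial}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\Loc}{{\mathrm{Loc}}}
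\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title[Brakke flows from the homogeneous $p$-harmonic map flow]{Brakke flows of every codimension as limits of the homogeneous $p$-harmonic map flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the homogeneous $p$-harmonic map flow, with a potential term and with $p$ decreasing to an integer $k$, is a phase field model for mean curvature flow in codimension $k$ which remains valid through singularities. For every $k \ge 1$, the energy measures of suitable weak solutions with bounded energy subconverge to a rectifiable Brakke flow, and no hypothesis on the limit is needed. If $k \ge 2$, the maps take values in $\Sph^k$ and the Brakke flow carries an integral cycle transported by the mean curvature. If $k = 1$, the potential may have any finite number of wells and the Brakke flow carries a moving partition. We construct the solutions globally in time and show that every integral cycle, and every partition of finite perimeter, occurs as initial datum. Theorems of this kind were previously known for two phases in codimension one, and in codimension two.
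\end{abstract}

\maketitle
{\small \tableofcontents}

\section{Introduction}

\subsection{Motivation and previous work}

Mean curvature flow develops singularities, and so it is studied in weak formulations, the oldest of which is Brakke's \cite{Bra78}. A basic problem is to obtain such weak flows as limits of parabolic equations for maps. In codimension one this was done by Ilmanen \cite{Ilm93}, who showed that the energy of solutions of the scalar Allen--Cahn equation converges to a Brakke flow; Tonegawa \cite{Ton03} proved that this flow is integral. In codimension two, Bethuel, Orlandi and Smets \cite{BOS06} obtained a rectifiable Brakke flow from the Ginzburg--Landau equation, and Parise, Pigati and Stern \cite{PPS24} obtained an integral one from the abelian Higgs equations. These theorems hold for all times and assume nothing about the limit.

To our knowledge, no theorem of this type is available in the two remaining cases. The first is codimension $k \ge 3$. Jerrard and Soner \cite{JS99} introduced a quasilinear Ginzburg--Landau system for $\R^k$-valued maps, and proved that the energy of its smooth solutions concentrates on a mean curvature flow for as long as that flow is smooth. The method of Ambrosio and Soner \cite{AS97} produces a Brakke flow past singularities, but it takes a lower density bound as a hypothesis.

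The second case is codimension one with three or more phases. The vectorial Allen--Cahn equation lacks a monotonicity formula in the correct dimension. Its convergence is known if one assumes that no energy is lost in the limit \cite{LS18}, or for as long as a strong solution exists \cite{FM24}; for stationary solutions in the plane, see \cite{Bet25}. In both cases, weak flows can be constructed by geometric methods \cite{Ilm94, KT17, SW20, ST24}. What has been missing is an equation for maps that converges to them.

\medskip

We take the equation from the work of Hupp and Mi\'skiewicz \cite{HM23} on the homogeneous $p$-harmonic map flow. For $p \ge 2$ they study its penalized and regularized form
\begin{equation}
\label{eq:HM}
\pl_t u - e^{\frac{2-p}{2}} \dv \big( e^{\frac{p-2}{2}} \nabla u \big) = -\tfrac12 K^2 \nabla F(u)\,,
\qquad e = |\nabla u|^2 + \delta^2 + K^2 F(u)\,.
\end{equation}
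With $p = k$ and $\delta = 0$ this is a system of the type considered in \cite{JS99}; for the scalar equation without potential, see \cite{BG13}. The main feature of \eqref{eq:HM} is a version of Struwe's monotonicity formula \cite{Str88} which scales like Huisken's formula in codimension $p$ \cite[Th.~2.13]{HM23}. Accordingly, the energy concentrates on a set of parabolic codimension at least $p$ \cite[Lem.~4.5]{HM23}, provided that smooth solutions exist. For $p = 2$, the concentration set is known to move by a generalized Brakke flow which is coupled to the limiting map \cite{LW02}. We will use the freedom in the choice of $p$ and $F$ to remove this coupling and to reach every codimension.

\subsection{Main results}

Let $\T^n$ be a flat torus, let $1 \le k < n$ and put $m := n-k$. For $k < p < k+1$ we consider the energy
\begin{equation}
\label{eq:energy}
E(u) := \int_{\T^n} \left( |\nabla u|^2 + \delta^2 + K^2 F(u) \right)^{p/2}\,,
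\qquad u \colon \T^n \to \cN\,,
\end{equation}
and its homogeneous gradient flow, that is, \eqref{eq:HM} with the constraint $u \in \cN$. There are two cases.
\begin{itemize}
\item \emph{Case I:} $k = 1$, $\cN = \R^d$, and $F$ has finitely many wells $a_1,\ldots,a_N$.
\item \emph{Case II:} $k \ge 2$, $\cN = \Sph^k$, and $F$ has one well $a$; for example $F(y) = |y-a|^2$.
\end{itemize}
A structure of width $\lambda$ around an $m$-plane has energy about $\lambda^{k-p}(1+K^2\lambda^2)^{p/2}$ per unit area. Thus the excess $p - k > 0$ prevents it from collapsing, as in the work of Sacks and Uhlenbeck \cite{SU81}, while the potential prevents it from spreading. As $p \searrow k$, the monotonicity formula becomes the one for codimension $k$.

We work with \emph{suitable} solutions (Definition \ref{def:suitable}). These are weak solutions that retain the local conservation laws of smooth ones. They exist for all times (Theorem \ref{th:existence}).

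A family of Radon measures $(\mu_t)_{t \ge 0}$ is an $m$-dimensional \emph{Brakke flow} if for a.e.\ $t$ the measure $\mu_t$ is $m$-rectifiable with generalized mean curvature $H$ normal to it, $H \in L^2(\mu_t \, dt)$, and
\begin{equation}
\label{eq:Brakke}
\int \varphi_{t_2} \, d\mu_{t_2} - \int \varphi_{t_1} \, d\mu_{t_1}
\le \int_{t_1}^{t_2} \!\! \int \left( \pl_t \varphi + H \cdot \nabla \varphi - \varphi |H|^2 \right) d\mu_t \, dt
\end{equation}
for all $0 \le t_1 < t_2$ and all nonnegative $\varphi \in C^1$.

\begin{theorem}
\label{th:main}
Suppose that
\begin{equation}
\label{eq:parameters}
p_j \searrow k\,, \qquad K_j \to \infty\,, \qquad \delta_j \to 0\,, \qquad \delta_j K_j \to \infty\,,
\end{equation}
and let $u^j$ be global suitable solutions with these parameters and with $E(u^j_0) \le \Lambda$. Extend $u^j$ to negative times by its initial map $u^j_0$, and let $\mu^j$ be its energy density. Then the following holds along a subsequence.
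\begin{enumerate}
\item[(a)] $\mu^j \wto \mu_t \, dt$ as measures on $\R \times \T^n$, where $\mu_t = \mu_0$ for $t \le 0$ and $(\mu_t)_{t \ge 0}$ is an $m$-dimensional Brakke flow. For a.e.\ $t > 0$ we have $\mu_t = \theta \, \cH^m \res \Sigma_t$, with $\Sigma_t$ closed and rectifiable and $\theta \ge \theta_0(n,k,F) > 0$.

\item[(b)] In Case II, there is a locally integral $(m+1)$-cycle $\bG$ in $\R \times \T^n$ such that
\[
(u^j)^* \alpha \wto \Big( \int_{\Sph^k} \alpha \Big) \, \bG
\quad \text{for each smooth $k$-form $\alpha$ vanishing near } a\,.
\]
Its time slices $\Gamma_t$ are integral $m$-cycles, continuous in $t \in \R$ in the flat norm and homologous to $\Gamma_0$, and
\[
\sigma_k \|\Gamma_t\| \le \mu_t \quad \text{for all } t\,, \qquad \sigma_k := k^{k/2} |\Sph^k|\,.
\]
The vector $(1,H)$ is tangent to $\bG$ at $\|\bG\|$-a.e.\ point with $t > 0$.

\item[(c)] In Case I, $u^j \to u = \sum_i a_i \chi_i$ in $L^1_\Loc(\R \times \T^n)$, where $\chi_i$ are the characteristic functions of a partition of locally finite perimeter. The map $t \mapsto u_t$ is continuous in $L^1$, the total variation measure of $u_t$ satisfies $|\nabla u_t| \le \mu_t$ for all $t$, and
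\[
\pl_t \chi_i + H \cdot \nabla \chi_i = 0 \quad \text{for } t > 0\,.
\]
\end{enumerate}
\end{theorem}

The measure $|\nabla u_t|$ in (c) is the area of the interfaces, weighted by the surface tensions $|a_i - a_l|$. Parts (b) and (c) exclude the sudden vanishing that \eqref{eq:Brakke} alone would allow. For instance, if $\Gamma_0$ is homologically nontrivial, then $\mu_t \neq 0$ for all $t$. The next theorem shows that all initial data can be attained.

\begin{theorem}
\label{th:data}
Assume \eqref{eq:parameters} and $K_j^{p_j-k} \to 1$; for example, take $p_j = k + 1/j$, $K_j = j$ and $\delta_j = j^{-1/2}$. Let $\Gamma_0$ be any integral $m$-cycle in $\T^n$ (Case II), or let $u_0$ be any $BV$ map with values in the wells (Case I). Then there are global suitable solutions $u^j$ as in Theorem \ref{th:main} whose limit starts from the given datum, with $\mu_0 = \sigma_k \|\Gamma_0\|$ or $\mu_0 = |\nabla u_0|$, respectively.
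\end{theorem}

If $\Gamma_0$ is a smooth submanifold, the limit agrees with the classical flow until the first singular time (Corollary \ref{cor:smooth}).

Let us state what is not claimed. As in \cite{BOS06}, the density $\theta$ is bounded from below but is not shown to be quantized. The theorems concern the flow of \eqref{eq:energy}, and they say nothing about the vectorial Allen--Cahn equation or the system of \cite{JS99}. Finally, we do not prove that suitable solutions are unique or smooth.

\subsection{Outline}

Section \ref{sec:flow} introduces suitable solutions and extends the monotonicity formula of \cite{HM23} to them. Section \ref{sec:small} proves a clearing-out theorem with a threshold that is uniform in all the parameters. This is the source of the lower density bound. It relies on the wells being isolated points, whereas in \cite{JS99} they form a sphere.

In Section \ref{sec:existence} we construct solutions as limits of translating solutions in one more dimension, following Ilmanen's elliptic regularization \cite{Ilm94}; see \cite{LSSW26} for a related approach to the harmonic map flow. The exponent enters in two ways. Since $p$ is not an integer, no energy concentrates for fixed parameters, an effect known for stationary $p$-harmonic maps \cite{NVV19}. Since $p > k$, the absence of topological singularities of codimension $k+1$ is preserved by weak limits, as in \cite{Whi88}.

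Section \ref{sec:limit} proves Theorem \ref{th:main}, with the stress tensor playing the role of a generalized varifold as in \cite{AS97}. Section \ref{sec:apps} proves Theorem \ref{th:data} and treats smooth flows. Two measure-theoretic facts are collected in the appendix.

\subsection{Notations and conventions}

\begin{notation}
\leavevmode
\begin{itemize}
\item Points of spacetime are $z = (t,x)$. A subscript $t$ denotes a time slice, $\pl_t$ is the time derivative, and $\nabla$, $\dv$ act in space. Functions on $\T^n$ are regarded as periodic functions on $\R^n$.
\item $Q_r(z) := (t-r^2,t+r^2) \times B_r(x)$ and $p' := p/(p-1)$.
\item $\omega$ is the volume form of $\Sph^k$. A locally integrable form $\gamma$ is identified with the current $\psi \mapsto \int \psi \wedge \gamma$. The mass measure of a current $\Gamma$ is $\|\Gamma\|$.
\item Unless stated otherwise, $c$ and $C$ depend only on $n$, $k$ and $F$. In particular, they are uniform in $p \in (k,k+1)$.
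\end{itemize}
\end{notation}

\section{The homogeneous flow with a potential} \label{sec:flow}

\subsection{Definitions and notation}

In both cases $F \colon \cN \to [0,\infty)$ is smooth, its zero set $Z$ is finite and nonempty, and its Hessian is positive definite on $Z$. In Case I we also assume that, for some $R$, we have $Z \subset B_R$ and $y \cdot \nabla F(y) \ge 0$ for $|y| \ge R$; all solutions are required to satisfy $|u| \le R$. In Case II, $Z = \{a\}$ and $\nabla F$ is the gradient on the sphere. Thus there is $\rho_0 > 0$ such that, on the range of our maps,
\begin{equation}
\label{eq:F}
\begin{gathered}
c \dist^2(\cdot,Z) \le F \le C \dist^2(\cdot,Z)\,, \qquad |\nabla F| \le C \sqrt F\,, \\
\nabla F(y) \cdot (y-a) \ge c F(y) \quad \text{if } a \in Z\,, \ |y-a| \le \rho_0\,.
\end{gathered}
\end{equation}
The parameters satisfy $k < p < k+1$ and $0 < \delta \le 1 \le K$. Note that $p < n$.

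\begin{notation}
For a map $u$ we write
\begin{gather*}
V := \delta^2 + K^2 F(u)\,, \qquad e := |\nabla u|^2 + V\,, \qquad w := e^{\frac{p-2}{2}}\,, \qquad \mu := e^{p/2}\,, \\
S_{il} := w \, \pl_i u \cdot \pl_l u\,, \qquad T := \mu I - p S\,, \qquad
J_i := w \, \pl_t u \cdot \pl_i u\,, \qquad D := w |\pl_t u|^2\,.
\end{gather*}
So $\mu$ is the energy density, $T$ is the stress tensor and $D$ is the dissipation.
\end{notation}

These quantities satisfy
\begin{equation}
\label{eq:algebra}
S \ge 0\,, \quad \tr S = \mu - wV\,, \quad |J \cdot X|^2 \le D \, S(X,X)\,, \quad
K^2 w |\nabla F(u)| \le C K e^{\frac{p-1}{2}}\,.
\end{equation}
The flow is
\begin{equation}
\label{eq:flow}
w \, \pl_t u - \dv(w \nabla u) + \tfrac12 K^2 w \nabla F(u) = w A(u)\,,
\end{equation}
where $A(u) = 0$ in Case I and $A(u) = |\nabla u|^2 u$ in Case II. Pairing \eqref{eq:flow} with $\pl_i u$ and with $\pl_t u$ shows that smooth solutions satisfy
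\begin{equation}
\label{eq:laws}
\dv T = -pJ\,, \qquad \pl_t \mu = p \dv J - pD\,.
\end{equation}

\begin{definition}
\label{def:suitable}
Let $\Omega \subset \R \times \R^n$ be open. A map $u \in W^{1,1}_\Loc(\Omega,\cN)$ with $\mu, D \in L^1_\Loc$ is a \emph{suitable solution} if
\begin{enumerate}
\item[(S1)] equation \eqref{eq:flow} holds in the sense of distributions;
\item[(S2)] $\int T : \nabla X = p \int J \cdot X$ for all $X \in C_c^\infty(\Omega,\R^n)$;
\item[(S3)] $p \int \varphi D \le \int (\mu \, \pl_t \varphi - p J \cdot \nabla \varphi)$ for all nonnegative $\varphi \in C_c^\infty(\Omega)$;
\item[(S4)] in Case II, $d(u^* \beta) = u^* (d\beta)$ in spacetime for every smooth form $\beta$ on $\Sph^k$ of degree $k-1$ or $k$.
\end{enumerate}
A map $u_0 \in W^{1,p}(\T^n,\cN)$ is \emph{admissible} if $|u_0| \le R$ in Case I, and if $d(u_0^* \omega) = 0$ in Case II. A \emph{global suitable solution} is a suitable solution on $(0,\infty) \times \T^n$ such that $u_t \to u_0$ in $L^1$ as $t \to 0$ for an admissible $u_0$, and $E(u_t) \le E(u_0)$ for a.e.\ $t$.
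\end{definition}

Smooth solutions are suitable. Since $e \ge \delta^2$, the forms in (S4) are locally integrable, and
\begin{equation}
\label{eq:time-derivative}
|\pl_t u|^{\min(p,2)} \le C(\delta) (\mu + D)\,.
\end{equation}
For a.e.\ $t$, equation \eqref{eq:flow} holds on the time slice and can be tested with any compactly supported map in $W^{1,p} \cap L^\infty$.

\begin{remark}
\label{rmk:forms}
Pullback by a bounded $W^{1,k}$ map commutes with $d$ on $(k-1)$-forms, as one sees by extending the form to the ambient space and mollifying the map. Every $k$-form on $\Sph^k$ is a multiple of $\omega$ plus an exact form. Hence, for $v \in W^{1,k}_\Loc$, the identities in (S4) are equivalent to $d(v^*\omega) = 0$. This condition rules out singularities of the type $x/|x|$ in codimension $k+1$, at which a vortex sheet could tear.
\end{remark}

\subsection{Basic properties of suitable solutions}

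Testing (S3) with the square of a cutoff and using $|J|^2 \le \mu D$ gives the local energy inequality
\begin{equation}
\label{eq:local-energy}
\int_{Q_r(z)} D \le C r^{-2} \int_{Q_{2r}(z)} \mu\,.
\end{equation}
For global solutions, the conservation laws extend to the initial time.

\begin{lemma}
\label{lem:initial}
Let $u$ be a global suitable solution. Then $p \iint D \le E(u_0)$, and
\begin{equation}
\label{eq:energy-initial}
p \iint \varphi D \le \int \varphi_0 \, \mu_0 + \iint (\mu \, \pl_t \varphi - p J \cdot \nabla \varphi)
\end{equation}
for all nonnegative $\varphi \in C^1_c([0,\infty) \times \T^n)$. The extension of $u$ by $u_0$ to negative times lies in $W^{1,1}_\Loc(\R \times \T^n)$, and in Case II it satisfies {\rm (S4)}.
\end{lemma}

\begin{proof}
Let $t \to 0$ outside a null set. The pair $(\nabla u_t, \sqrt{V_t})$ converges weakly in $L^p$ to $(\nabla u_0, \sqrt{V_0})$, and its norm does not exceed that of the limit. So it converges strongly. Now test (S3) with $\varphi \min(t/\tau,1)$ and let $\tau \to 0$. Taking first $\varphi = \varphi(t)$ gives the bound on $D$, after which a general $\varphi$ gives \eqref{eq:energy-initial}. By \eqref{eq:time-derivative}, the extension is in $W^{1,1}_\Loc$.

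It satisfies (S4) for $t < 0$ by Remark \ref{rmk:forms}. Multiply a test form by $\min(|t|/\tau,1)$. The two terms that contain the derivative of this cutoff cancel as $\tau \to 0$, because $u_t^* \beta \to u_0^* \beta$ in $L^1$.
\end{proof}

\subsection{The monotonicity formula}

The following is a localized form of \cite[Th.~2.13]{HM23}. We include the proof because our solutions are not smooth and $p$ may be less than $2$.

\begin{theorem}[Monotonicity formula]
\label{th:monotonicity}
Let $u$ be suitable in $\Omega$ and let $f \in C_c^\infty(\Omega)$ be nonnegative. Given $(t_*,x_*)$, put $\tau = t_* - t$, $\xi = x - x_*$ and $G = \tau^{\frac{p-n}{2}} \exp(-|\xi|^2/4\tau)$. Then for $t < t_*$, in the sense of distributions,
\[
\frac{d}{dt} \int f G \mu
\le \int G \left( \mu \, \pl_t f - T : \nabla^2 f \right)
- p \int f G w \left( \Big| \pl_t u - \frac{\xi \cdot \nabla u}{2\tau} \Big|^2 + \frac{V}{2\tau} \right).
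\]
\end{theorem}

\begin{proof}
By (S3),
\[
\frac{d}{dt} \int f G \mu \le \int \mu \, \pl_t (fG) - p \int J \cdot (f \nabla G + G \nabla f) - p \int f G D\,.
\]
Since $T$ is symmetric, (S2) with $X = f \nabla G - G \nabla f$ gives
\[
-p \int G \, J \cdot \nabla f = \int T : (f \nabla^2 G - G \nabla^2 f) - p \int f \, J \cdot \nabla G\,.
\]
Finally, $\nabla G = -G \xi / 2\tau$, and the identity $\tr T = (n-p) \mu + p wV$ yields
\[
\mu \, \pl_t G + T : \nabla^2 G = -p G \left( \frac{S(\xi,\xi)}{4\tau^2} + \frac{wV}{2\tau} \right).
\]
The terms containing $D$, $J \cdot \xi$ and $S(\xi,\xi)$ add up to the square in the statement.
\end{proof}

Let us write $\Theta(z,r) := r^{p-n-2} \int_{Q_r(z)} \mu$.

\begin{corollary}
\label{cor:Morrey}
If $u$ is suitable in $Q_{8r}(z_0)$, then for a.e.\ $t$ with $|t-t_0| < r^2$,
\[
s^{p-n} \int_{B_s(x)} \mu_t \le C \, \Theta(z_0,8r)
\qquad \text{for all balls } B_s(x) \subset B_{4r}(x_0)\,.
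\]
\end{corollary}

\begin{proof}
By parabolic scaling, assume $z_0 = 0$ and $r = 1$. Take $f \in C_c^\infty(Q_8)$ equal to $1$ on $[-4,4] \times B_6$, take the pole $(t+s^2,x)$, and integrate the monotonicity formula up to time $t$. We have $G \le C$ wherever the derivatives of $f$ do not vanish, $|T| \le C \mu$, and $G \ge c s^{p-n}$ on $\{t\} \times B_s(x)$. To make the exceptional set of times independent of the ball, use a countable dense set of poles first.
\end{proof}

\section{Estimates in regions of small energy} \label{sec:small}

\subsection{The curvature term}

In Case II the right-hand side of \eqref{eq:flow} is only integrable. We show that it is a small perturbation wherever the scaled energy is small. The argument combines H\'elein's conservation law \cite{Hel90} with Hardy--$BMO$ duality, as in \cite{Eva91, TW95}. We use the following consequence of \cite[Th.~II.1]{CLMS93} and Fefferman's theorem: if $Y \in L^{p'}(\R^n)$ is divergence free, $\varphi \in W^{1,p}(\R^n)$ and $v$ is bounded, then
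\begin{equation}
\label{eq:CLMS}
\Big| \int v \, Y \cdot \nabla \varphi \Big| \le C \|v\|_{BMO} \|Y\|_{p'} \|\nabla \varphi\|_p\,,
\end{equation}
with a constant that is locally uniform in $p \in (1,\infty)$.

\begin{lemma}
\label{lem:curvature}
In Case II, consider a time slice on which \eqref{eq:flow} holds in $B_{4r}$. Suppose that $Kr \le 1$ and that $s^{p-n} \int_{B_s(x)} \mu \le \eps$ for all $B_s(x) \subset B_{4r}$. Then every bounded $\varphi \in W^{1,p}_0(B_r,\R^{k+1})$ satisfies
\[
\Big| \int w A(u) \cdot \varphi \Big|
\le C \eps^{1/p} \|\nabla \varphi\|_p \Big( \int_{B_{2r}} \mu + r^2 D \Big)^{1/p'}.
\]
\end{lemma}

\begin{proof}
Rescale so that $r = 1$; this replaces $K$ by $Kr \le 1$. Put $M := \int_{B_2} (\mu + D)$ and
\[
\Psi^{il} := w (u^i \nabla u^l - u^l \nabla u^i)\,.
\]
Since $|u| = 1$, we have $w |\nabla u|^2 u^i = \sum_l \Psi^{il} \cdot \nabla u^l$. By \eqref{eq:flow},
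\[
\dv \Psi^{il} = u^i g^l - u^l g^i\,, \qquad g := w \, \pl_t u + \tfrac12 K^2 w \nabla F(u)\,.
\]
As $p \ge 2$, we have $|g| \le \sqrt{wD} + C e^{\frac{p-1}{2}} \le C (\mu + D)^{1/p'}$. So $\Psi^{il}$ and $\dv \Psi^{il}$ are bounded in $L^{p'}(B_2)$ by $C M^{1/p'}$.

Fix $i,l$ and a cutoff $\eta \in C_c^\infty(B_2)$ equal to $1$ on $B_1$. Let $\Psi := \eta \Psi^{il}$ and $Y := \nabla \Delta^{-1} \dv \Psi$. Then $\Psi - Y$ is divergence free, and $\|Y\|_{W^{1,p'}(\R^n)} \le C M^{1/p'}$ by the Calder\'on--Zygmund estimate. Let $v := \eta (u^l - \fint_{B_2} u^l)$. The inequalities of Poincar\'e and John--Nirenberg give
\[
\|v\|_{BMO(\R^n)} + \|v\|_{np} \le C \eps^{1/p}\,.
\]
Integrating by parts,
\[
\int \varphi^i \, \Psi^{il} \cdot \nabla u^l
= - \int v \, (\Psi - Y) \cdot \nabla \varphi^i - \int v \left( Y \cdot \nabla \varphi^i + \varphi^i \dv \Psi \right).
\]
The first integral is estimated by \eqref{eq:CLMS}. In the second, Sobolev's inequality bounds $Y$ in $L^{p'n/(n-1)}$ and $\varphi$ in $L^{pn/(n-1)}$. So the bracket is bounded in $L^{(np)'}(B_1)$ by $C M^{1/p'} \|\nabla \varphi\|_p$, and H\"older's inequality finishes the proof.
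\end{proof}

\subsection{The clearing-out theorem}

We now show that in the limit \eqref{eq:parameters}, small energy implies no energy. The proof takes place at the length scale $1/K$ of the potential.

\begin{theorem}[Clearing-out]
\label{th:clearing}
There is $\eps_0(n,k,F) > 0$ with the following property. Let $u^j$ be as in Theorem \ref{th:main}, and suppose that $\mu^j \wto \mu$. If $Q_r(z) \subset \{t > 0\}$ and $\mu(Q_r(z)) < \eps_0 r^{m+2}$, then $\mu$ vanishes in a neighborhood of $z$.
\end{theorem}

\begin{proof}
Write $z = (t_0,x_0)$ and $r_1 := r/9$. Since $p_j \to k$, Corollary \ref{cor:Morrey} shows that for large $j$ and a.e.\ $t$ with $|t-t_0| < r_1^2$,
\[
s^{p_j-n} \int_{B_s(x)} \mu^j_t \le \eps := C \eps_0 \qquad \text{for all } B_s(x) \subset B_{4r_1}(x_0)\,.
\]
We drop the index $j$ from $u$, $e$, $w$ and the parameters. By a \emph{small ball} we mean a ball of radius $1/K$ centered in $B_{2r_1}(x_0)$.

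\smallskip

\textsc{Step 1.} \emph{On each time slice, $u$ is close to a single well.} For a small ball $B$, let $\Theta_B := K^{-p} \fint_B \mu^j_t \le C \eps$. By Poincar\'e's inequality and \eqref{eq:F}, the mean of $u$ over $B$ lies within $C \Theta_B^{1/p}$ of some $a_B \in Z$. So the Sobolev--Poincar\'e inequality gives
\[
\fint_B |u - a_B|^{\frac{pn}{n-1}} \le C \Theta_B^{\frac{n}{n-1}}\,.
\]
If $\eps_0$ is small, two small balls whose centers are within $1/K$ of each other have the same well. Hence $a_B = a$ depends only on $j$ and $t$. With $W := \{|u-a| > \rho_0\}$ we obtain
\begin{equation}
\label{eq:small-ball}
K^p \int_B |u-a|^p \le C \int_B \mu^j_t\,, \qquad
K^p |W \cap B| \le C \eps^{\frac{1}{n-1}} \int_B \mu^j_t\,.
\end{equation}

\smallskip

\textsc{Step 2.} \emph{A decay estimate.} Let $Q_{4\rho}(z') \subset Q_{r_1}(z)$, and let $\phi \in C_c^\infty(Q_{2\rho}(z'))$ be a cutoff equal to $1$ on $Q_\rho(z')$. Test \eqref{eq:flow} on each slice with $\phi (u-a)$. By \eqref{eq:F} and \eqref{eq:algebra},
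\[
\tfrac12 K^2 w \nabla F(u) \cdot (u-a) \ge c K^2 w F(u) - C K e^{\frac{p-1}{2}} \mathbf{1}_W\,.
\]
Integrating in time, we get
\begin{align*}
c \int \phi \mu^j
& \le \int \phi w \delta^2 + \int |\nabla \phi| \, e^{\frac{p-1}{2}} |u-a| + \int \phi w |\pl_t u| |u-a| \\
& \quad + C \int \phi K e^{\frac{p-1}{2}} \mathbf{1}_W + \int \Big| \int w A(u) \cdot \phi (u-a) \, dx \Big| \, dt \\
& =: (I) + (II) + (III) + (IV) + (V)\,.
\end{align*}
Cover the spatial support of $\phi$ by small balls $B$ such that the balls $2B$ have bounded overlap. Summing \eqref{eq:small-ball} gives $\int_{\supp \phi} |u-a|^p = O(K^{-p})$. Therefore $(II) \to 0$ by H\"older's inequality. Also $(I) \to 0$, since $w \delta^2 \le \delta^p$ if $p < 2$, while $w \le 1 + \mu^j$ if $p \ge 2$.

For $(III)$, recall that $\iint D^j \le \Lambda$. So it is enough to show that $\int_{\supp \phi} w |u-a|^2 \to 0$. If $p \ge 2$, this integral is $O(K^{-2})$ by H\"older's inequality. If $p < 2$, we use $w \le \delta^{p-2}$ and $|u-a|^2 \le C |u-a|^p$. The integral is then $O(\delta^{p-2} K^{-p}) = O((\delta K)^{-1})$.

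For $(IV)$, H\"older's inequality and \eqref{eq:small-ball} give, on each small ball,
\[
\int_{W \cap B} K e^{\frac{p-1}{2}}
\le \Big( \int_B \mu^j_t \Big)^{1/p'} \big( K^p |W \cap B| \big)^{1/p}
\le C \eps^{\frac{1}{p(n-1)}} \int_B \mu^j_t\,.
\]

The term $(V)$ occurs only in Case II. Take a partition of unity $\eta_B$ subordinate to the cover, with $|\nabla \eta_B| \le CK$. By \eqref{eq:small-ball}, for large $j$ the map $\varphi = \eta_B \phi (u-a)$ satisfies $\|\nabla \varphi\|_p^p \le C \int_B \mu^j_t$. Lemma \ref{lem:curvature} with radius $1/K$ now gives
\[
(V) \le C \eps^{1/p} \int_{Q_{3\rho}(z')} \left( \mu^j + K^{-2} D^j \right).
\]
Letting $j \to \infty$ and using $p < n$, we conclude that
\[
\mu(Q_\rho(z')) \le C \eps^{1/n^2} \mu(Q_{4\rho}(z'))\,.
\]

\smallskip

\textsc{Step 3.} Choose $\eps_0$ so that $C \eps^{1/n^2} \le 4^{-n-3}$. By iteration, $\mu(Q_\rho(z')) = O(\rho^{n+3})$ uniformly for $z'$ near $z$. A bounded set is covered by $O(\rho^{-n-2})$ such cylinders, so $\mu = 0$ near $z$.
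\end{proof}

\section{Existence of suitable solutions} \label{sec:existence}

In this section $p$, $\delta$ and $K$ are fixed, and constants may depend on them.

\subsection{Compactness for non-integer exponents}

The next result is local and holds in every dimension $n > k$. We will apply it in dimension $n+1$.

\begin{proposition}
\label{prop:compactness}
Let $u^j$ be suitable solutions in $\Omega$ with $\mu^j$ bounded in $L^1_\Loc$. Then along a subsequence $u^j \to u$ a.e.\ and $\nabla u^j \to \nabla u$ in $L^p_\Loc$, where $u$ is a suitable solution.
\end{proposition}

\begin{proof}
By \eqref{eq:local-energy} and \eqref{eq:time-derivative}, $D^j$ is bounded in $L^1_\Loc$ and $u^j$ is bounded in $W^{1,\min(p,2)}_\Loc$. So we may assume that $u^j \to u$ a.e.\ and in every $L^q_\Loc$ with $q < \infty$, and that $\nabla u^j \wto \nabla u$ in $L^p_\Loc$. Put
\[
b^j(\xi) := (|\xi|^2 + V^j)^{\frac{p-2}{2}} \xi\,, \qquad
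\Xi^j := \big( b^j(\nabla u^j) - b^j(\nabla u) \big) \cdot \nabla (u^j - u) \ge 0\,.
\]
We may assume that $\mu^j \wto \bar\mu$ and $\Xi^j \wto \nu$ as measures. Then $|\nabla u|^p \le \bar\mu$ and $\nu \le C \bar\mu$. By the standard monotonicity inequalities for $b^j$, the gradients converge strongly if $\nu = 0$.

\smallskip

\textsc{Step 1.} \emph{An estimate for $\nu$.} Test \eqref{eq:flow} with $\phi (u^j - u)$, where $\phi$ is a cutoff. The terms containing $\nabla \phi$ and $\nabla F$ tend to zero. So does the term containing $\pl_t u^j$, because $\sqrt{w^j} (u^j - u) \to 0$ in $L^2_\Loc$. Since $b^j(\nabla u)$ converges strongly in $L^{p'}_\Loc$, we obtain
\[
\int \phi \, d\nu = \lim_{j \to \infty} \int w^j A(u^j) \cdot \phi (u^j - u)\,.
\]
In Case I this shows that $\nu = 0$.

In Case II, let $r \le 1/K$ and $Q_{9r}(z) \subset \Omega$, and take $\phi \in C_c^\infty(Q_r(z))$ equal to $1$ on $Q_{r/2}(z)$. Apply Corollary \ref{cor:Morrey} and Lemma \ref{lem:curvature} on each slice, integrate in time and use \eqref{eq:local-energy}. This gives
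\begin{equation}
\label{eq:defect}
\nu(Q_{r/2}(z)) \le C \, \bar\Theta(z,9r)^{1/p} \, \bar\mu(Q_{9r}(z))\,,
\qquad \bar\Theta(z,r) := r^{p-n-2} \bar\mu(Q_r(z))\,.
\end{equation}

\smallskip

\textsc{Step 2.} \emph{The set $\cS := \{ z : \limsup_{r \to 0} \bar\Theta(z,r) > 0 \}$ is $\bar\mu$-null.} By Corollary \ref{cor:Morrey}, $\bar\mu = \bar\mu_t \, dt$. Along a subsequence, $S^j \wto \bar S \bar\mu$ with $\bar S \ge 0$ and $\tr \bar S \le 1$. Also $J^j \wto \bar J \bar\mu$, because $|J^j|^2 \le \mu^j D^j$. By (S2), the divergence of $(I - p \bar S) \bar\mu_t$ is a measure for a.e.\ $t$.

The eigenvalue $1/p$ of $\bar S$ has multiplicity at most $p$, hence at most $k$. So $I - p \bar S$ has rank at least $n-k$, and Theorem \ref{th:ADHR} gives $\bar\mu_t \ll \cH^{n-k}$. On the other hand, Lemma \ref{lem:slicing} shows that for a.e.\ $t$ the slice $\cS_t$ has $\sigma$-finite $\cH^{n-p}$ measure. Since $n-p < n-k$, it follows that $\bar\mu(\cS) = 0$.

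\smallskip

\textsc{Step 3.} Let $L \subset \Omega$ be a compact set on which $\bar\Theta(\cdot,r) \to 0$ uniformly. Cover $L$ by cylinders $Q_{r/2}(z_i)$ with $z_i \in L$, such that the cylinders $Q_{9r}(z_i)$ have bounded overlap. Summing \eqref{eq:defect} and letting $r \to 0$ gives $\nu(L) = 0$. By Step 2 and Egorov's theorem, such sets exhaust $\Omega$ up to a $\bar\mu$-null set. Hence $\nu = 0$.

\smallskip

\textsc{Step 4.} \emph{The limit is suitable.} We may now assume that $w^j \to w$ a.e., and so $\sqrt{w^j} \, \pl_t u^j \wto \sqrt w \, \pl_t u$ in $L^2_\Loc$. Each term of (S1)--(S4), apart from $D^j$, either converges strongly in $L^1_\Loc$ or is the product of $\sqrt{w^j} \, \pl_t u^j$ with a factor that converges strongly in $L^2_\Loc$. In (S4) the square of this factor is at most $C (e^j)^{k-p/2} \le C \mu^j$. Finally, $\int \varphi D$ is lower semicontinuous.
\end{proof}

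\subsection{Elliptic regularization}

The homogeneous flow has the same relation to weighted $p$-harmonic maps as mean curvature flow has to translating solitons. This allows us to follow the scheme of \cite{Ilm94}.

\begin{theorem}
\label{th:existence}
For every admissible $u_0$ there is a global suitable solution with initial map $u_0$.
\end{theorem}

\begin{proof}
We add a spatial variable $s \in \R$. For maps on $\T^n \times \R$, the quantities $e$, $w$, $\mu$, $S$ and $T$ are formed with the full gradient in $(x,s)$. Put $E_0 := E(u_0)$ and fix $h \in (0,1)$.

\smallskip

\textsc{Step 1.} \emph{Minimization.} Consider
\[
I_h(v) := \int_0^\infty \!\! \int_{\T^n} \exp(-s/h) \, \mu \, dx \, ds
\]
on maps $v \in W^{1,p}_\Loc(\T^n \times \R,\cN)$ with $v = u_0$ for $s \le 0$. In Case II we also require $d(v^* \omega) = 0$. This class is weakly closed, because $k \times k$ minors are weakly continuous in $W^{1,p}$ for $p > k$ \cite[Th.~8.20]{Dac08}. In Case I, the projection onto $\overline{B_R}$ does not increase $I_h$. So there is a minimizer $v$, with $|v| \le R$ in Case I. Comparison with the map that is independent of $s$ gives $I_h(v) \le h E_0$.

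The class is invariant under diffeomorphisms of the domain that are compactly supported in $\{s > 0\}$. It is also invariant under the usual outer variations. Indeed, in Case II these are $v_\tau = \Phi_\tau \circ (\mathrm{id},v)$, where
\[
\Phi_\tau(x,s,y) = \frac{y + \tau \varphi(x,s)}{|y + \tau \varphi(x,s)|}\,.
\]
The form $\Phi_\tau^* \omega - \Phi_0^* \omega$ is exact, so $v_\tau^* \omega - v^* \omega$ is exact by Remark \ref{rmk:forms}. Outer and inner variations therefore give, in $\{s > 0\}$,
\begin{equation}
\label{eq:translator}
h^{-1} w \, \pl_s v - \dv(w \nabla v) + \tfrac12 K^2 w \nabla F(v) = w A(v)\,,
\qquad \dv T = -\tfrac ph \, S \mathbf{e}_s\,,
\end{equation}
where $\mathbf{e}_s$ is the unit vector in the $s$-direction.

\smallskip

\textsc{Step 2.} \emph{The map $U^h(t,x,s) := v(x, s + t/h)$ is a suitable solution in $(0,\infty) \times \T^n \times (0,1)$.} For this map $J = h^{-1} S \mathbf{e}_s$ and $D = h^{-2} S_{ss}$, so \eqref{eq:translator} gives (S1) and (S2). The $s$-component of the second equation, divided by $h$, reads $\pl_t \mu = p \dv J - pD$. This gives (S3). Condition (S4) holds for $v$ by Remark \ref{rmk:forms}, and hence for $U^h$.

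\smallskip

\textsc{Step 3.} \emph{Energy estimates.} For the map $v$, let
\[
\mathsf E(s) := \int_{\T^n} \mu \, dx\,, \qquad \mathsf S(s) := \int_{\T^n} w |\pl_s v|^2 \, dx\,, \qquad \mathsf G := \mathsf E - p \mathsf S\,.
\]
Integrating the $s$-component of \eqref{eq:translator} over $\T^n$ gives $\mathsf G' = -\frac ph \mathsf S$. Hence
\[
\big( \exp(-s/h) \, \mathsf G \big)' = -h^{-1} \exp(-s/h) \, \mathsf E\,.
\]
The function $\exp(-s/h) \mathsf G$ is integrable, so its limit at infinity is zero. It follows that $\mathsf G \ge 0$ and $\mathsf G(0^+) = I_h(v)/h \le E_0$. As $\mathsf G$ is nonincreasing, we conclude that
\begin{equation}
\label{eq:translator-energy}
p \int_0^\infty \mathsf S \, ds \le h E_0\,, \qquad
\int_b^{b+1} \mathsf E \, ds \le (1+h) E_0 \quad \text{for all } b \ge 0\,.
\end{equation}
Since $w^{-1} \le C(1+\mu)$, the Cauchy--Schwarz inequality also gives
\begin{equation}
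\label{eq:translator-trace}
\| v(\cdot,s) - u_0 \|_{L^1(\T^n)} \le C(E_0) \sqrt{h(s+1)}\,.
\end{equation}

\smallskip

\textsc{Step 4.} \emph{The limit $h \to 0$.} By \eqref{eq:translator-energy}, the energy of $U^h$ on $\T^n \times (0,1)$ is at most $(1+h) E_0$ at each time, and $\iint w |\pl_s U^h|^2 \le h^2 E_0$. By Proposition \ref{prop:compactness}, a subsequence converges strongly to a suitable solution $u$ that is independent of $s$. Thus $u$ is a suitable solution on $(0,\infty) \times \T^n$, and $E(u_t) \le E_0$ for a.e.\ $t$. Finally, \eqref{eq:translator-trace} gives $\|u_t - u_0\|_{L^1} \le C(E_0) \sqrt t$.
\end{proof}

\section{The limit $p \searrow k$} \label{sec:limit}

This section proves Theorem \ref{th:main}. Each time slice of $\mu^j$ has mass at most $\Lambda$, and $p_j \iint D^j \le \Lambda$ by Lemma \ref{lem:initial}. For negative times $J^j$ and $D^j$ vanish. After passing to a subsequence, we have the following convergence of measures on $\R \times \T^n$:
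\[
\mu^j \wto \mu = \mu_t \, dt\,, \qquad S^j \wto \bar S \mu\,, \qquad p_j D^j \wto \cD\,, \qquad p_j J^j \wto -H \mu\,.
\]
Here $\bar S \ge 0$ and $\tr \bar S \le 1$. The last limit has the stated form, with $H \in L^2(\mu)$, by the third inequality in \eqref{eq:algebra} and the Riesz representation theorem. The same inequality gives
\begin{equation}
\label{eq:CS}
\Big| \int \varphi \, H \cdot X \, d\mu \Big|^2 \le \int \varphi \, d\cD \cdot \int \varphi \, k \bar S(X,X) \, d\mu
\end{equation}
for continuous $\varphi \ge 0$ with compact support and all $X \in L^2(\mu)$.

\subsection{Convergence to a Brakke flow}

\begin{proof}[Proof of Theorem \ref{th:main}(a)]
\textsc{Step 1.} \emph{The density.} Let $\Sigma$ be the support of $\mu$ in $\{t > 0\}$. By Theorem \ref{th:clearing}, $\mu(Q_r(z)) \ge \eps_0 r^{m+2}$ for all $z \in \Sigma$ and all small $r$. Lemma \ref{lem:slicing} gives
\[
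c \int_I \cH^m(\Sigma_t \cap O) \, dt \le \int_I \mu_t(O) \, dt
\]
for every open interval $I \subset (0,\infty)$ and every open set $O$. Let $O$ run over finite unions of sets from a countable base. We find that, for a.e.\ $t > 0$,
\begin{equation}
\label{eq:density}
\mu_t \ge c \, \cH^m \res \Sigma_t\,, \qquad \mu_t(\T^n \setminus \Sigma_t) = 0\,.
\end{equation}
Thus $\mu_t$ is carried by a set of finite $\cH^m$ measure. In particular, its upper $m$-density is positive $\mu_t$-a.e.

\smallskip

\textsc{Step 2.} \emph{Rectifiability.} Put $P := I - k \bar S$. By (S2), for a.e.\ $t > 0$,
\begin{equation}
\label{eq:first-variation}
\int P : \nabla X \, d\mu_t = - \int H \cdot X \, d\mu_t \qquad \text{for all } X \in C^1(\T^n,\R^n)\,.
\end{equation}
Since $\tr \bar S \le 1$, the matrix $P$ has rank at least $m$. By Theorem \ref{th:ADHR} and Step 1, the measure $\mu_t$ is $m$-rectifiable, and the kernel of $P$ is its normal space. So $\bar S = I/k$ on this $k$-dimensional space. As $\bar S \ge 0$ and $\tr \bar S \le 1$, the matrix $\bar S$ vanishes on the tangent space.

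Hence $P$ is the orthogonal projection onto the tangent space, and \eqref{eq:first-variation} says that $H$ is the generalized mean curvature of $\mu_t$. Together with \eqref{eq:density}, this also gives $\mu_t = \theta \, \cH^m \res \Sigma_t$ with $\theta \ge c$.

\smallskip

\textsc{Step 3.} \emph{Brakke's inequality.} We have $k \bar S = I - P$. Taking $X = PH$ in \eqref{eq:CS} shows that $H$ is normal. Taking $X = H$ then shows that $|H|^2 \mu \le \cD$. Passing to the limit in \eqref{eq:energy-initial}, we obtain
\begin{equation}
\label{eq:Brakke-weak}
0 \le \int \varphi_0 \, d\mu_0 + \int_0^\infty \!\! \int \left( \pl_t \varphi + H \cdot \nabla \varphi - \varphi |H|^2 \right) d\mu_t \, dt
\end{equation}
for all nonnegative $\varphi \in C^1_c([0,\infty) \times \T^n)$. In particular, $t \mapsto \int \psi \, d\mu_t$ has locally bounded essential variation for each $\psi \in C^1(\T^n)$. So after a change on a null set of times, $t \mapsto \mu_t$ is weakly continuous from the left. Multiplying $\varphi$ by cutoffs in time then turns \eqref{eq:Brakke-weak} into \eqref{eq:Brakke}.
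\end{proof}

\subsection{The limiting cycle and the limiting partition}

We first prove parts (b) and (c) apart from their last assertions, which are treated in the next subsection. We will use that $\sqrt{\mu^j D^j} = e^{\frac{p-1}{2}} |\pl_t u^j|$. Since $2\sqrt{\mu^j D^j} \le \eta D^j + \mu^j/\eta$ for every $\eta > 0$, any weak limit of $\mu^j + \sqrt{\mu^j D^j}$ is absolutely continuous with respect to $\mu$.

\begin{proof}[Construction in Case II]
Let $L \subset \Sph^k \setminus \{a\}$ be compact. Where $u^j \in L$, we have $e \ge c_L K_j^2$, which exceeds $1$ for large $j$. So if $\alpha$ is a $k$-form and $\beta$ is a $(k-1)$-form, both supported in $L$, then their spacetime pullbacks satisfy
\begin{equation}
\label{eq:pullbacks}
\begin{aligned}
|(u^j)^* \alpha| & \le C \|\alpha\|_\infty \big( \mu^j + \sqrt{\mu^j D^j} \big)\,, \\
|(u^j)^* \beta| & \le C_L K_j^{-1} \|\beta\|_\infty \big( \mu^j + \sqrt{\mu^j D^j} \big)\,.
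\end{aligned}
\end{equation}

Up to a null set, the domain of a Sobolev map is a countable union of sets on which it agrees with $C^1$ maps. So the coarea formula \cite[3.2.22]{Fed69} applies; compare \cite{ABO03}. It shows that for a.e.\ $y \in \Sph^k$ the fiber of $u^j$ over $y$ defines an integer rectifiable $(m+1)$-current $\bG^j_y$, with
\[
(u^j)^* (g \omega) = \int_{\Sph^k} g(y) \, \bG^j_y \, dy\,, \qquad
|(u^j)^* (g \omega)| = \int_{\Sph^k} |g(y)| \, \|\bG^j_y\| \, dy\,.
\]
By (S4) and Lemma \ref{lem:initial}, the form $(u^j)^*(g \omega)$ is closed for every smooth $g$. Hence $\pl \bG^j_y = 0$ for a.e.\ $y$.

We claim that almost all fibers have the same limit. Fix a test form $\psi$ and let $f_j(y) := \bG^j_y(\psi)$. By \eqref{eq:pullbacks}, $f_j$ is bounded in $L^1_\Loc(\Sph^k \setminus \{a\})$. By (S4) and \eqref{eq:pullbacks}, for $\beta$ supported in $L$,
\[
\Big| \int_{\Sph^k} f_j \, d\beta \Big| = \Big| \int d\psi \wedge (u^j)^* \beta \Big| \le C(L,\psi,\Lambda) \, K_j^{-1} \|\beta\|_\infty\,.
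\]
So the total variation of $f_j$ tends to zero locally in the connected set $\Sph^k \setminus \{a\}$. A subsequence therefore converges to a constant, in $L^1_\Loc$ and a.e. We arrange this simultaneously for a countable dense family of forms $\psi$.

By \eqref{eq:pullbacks} and Fatou's lemma, for a.e.\ $y$ the integrals $\int \exp(-|t|) \, d\|\bG^j_y\|$ are bounded along a further subsequence. By the Federer--Fleming compactness theorem \cite[4.2.17]{Fed69}, the common limit $\bG$ is a locally integral cycle. Moreover $(u^j)^* \alpha \wto (\int \alpha) \bG$, and \eqref{eq:pullbacks} gives $\|\bG\| \ll \mu$.

In particular $\|\bG\|$ does not charge any time slice. So the slices $\Gamma_t$ are defined for every $t$, and $\Gamma_{t_2} - \Gamma_{t_1}$ is the boundary of the projection of $\bG \res \{t_1 < t < t_2\}$ to $\T^n$. This gives flat continuity and the statement on homology. For $t \le 0$, the slice is the limit of $(u_0^j)^* \alpha / \int \alpha$.

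On a time slice, $u^* \omega$ is a simple $k$-covector of length at most $k^{-k/2} |\nabla u|^k$. Take $\alpha = g \omega$ with $0 \le g \le 1$. Since $|\nabla u^j|^k \le \mu^j$ where $e \ge 1$, we obtain
\[
\Big( \int_{\Sph^k} g \Big) \|\Gamma_t\| \le k^{-k/2} \mu_t \qquad \text{for a.e.\ } t\,.
\]
Letting $g$ increase to $1$ gives $\sigma_k \|\Gamma_t\| \le \mu_t$. This inequality and the integrality of $\Gamma_t$ extend to every $t$ by approximation from the left.
\end{proof}

\begin{proof}[Construction in Case I]
Let $g_i \colon \R^d \to [0,1]$ be smooth, equal to $1$ near $a_i$ and equal to $0$ near the other wells. As in \eqref{eq:pullbacks}, the spacetime gradient of $g_i(u^j)$ is bounded by $C(\mu^j + \sqrt{\mu^j D^j})$ for large $j$. So along a subsequence $g_i(u^j) \to \chi_i$ in $L^1_\Loc$, where $\chi_i \in BV_\Loc$ and the spacetime derivative of $\chi_i$ is absolutely continuous with respect to $\mu$. In particular, $t \mapsto \chi_{i,t}$ is continuous in $L^1$.

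Since $\int_{\T^n} F(u^j_t)^{p_j/2} \le \Lambda K_j^{-p_j}$, the $\chi_i$ are characteristic functions of a partition, and $u^j \to u = \sum_i a_i \chi_i$. For $\varphi \ge 0$, H\"older's inequality gives
\[
\int \varphi |\nabla u^j| \le \Big( \int \varphi \mu^j \Big)^{1/p_j} \Big( \int \varphi \Big)^{1 - 1/p_j} \longrightarrow \int \varphi \, d\mu\,.
\]
By lower semicontinuity $|\nabla u_t| \le \mu_t$, first for a.e.\ $t$ and then for every $t$.
\end{proof}

\subsection{Transport by mean curvature}

It remains to identify the velocity of the limiting object with $H$. The argument is the one used for hypersurfaces in \cite{MR08, ST24}.

\begin{lemma}
\label{lem:transport}
Let $\cR \subset (0,\infty) \times \T^n$ be $(m+1)$-rectifiable with locally finite measure, and suppose that $\cH^{m+1} \res \cR \ll \mu$. Then $(1,H)$ is tangent to $\cR$ at $\cH^{m+1}$-a.e.\ point.
\end{lemma}

\begin{proof}
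By \eqref{eq:Brakke-weak}, the distribution $\lambda := \pl_t \mu + \dv(H\mu)$ is nonpositive in $\{t > 0\}$, so it is a Radon measure. Let $f$ be the density of the absolutely continuous part of $\mu$ with respect to $\cH^{m+1} \res \cR$. By assumption, $f > 0$ a.e.\ on $\cR$.

We use Euclidean dilations of spacetime. By the differentiation theorem for measures, the following holds at a.e.\ $z \in \cR$, with $\Pi$ the approximate tangent plane. First, $|\lambda|(B_r(z)) = O(r^{m+1})$. Second, the blow-ups of $(1,H)\mu$ at $z$, normalized by $r^{-m-1}$, converge to $(1,H(z)) f(z) \, \cH^{m+1} \res \Pi$.

The divergences of these blow-ups have mass $O(r)$ on bounded sets. So the limit is divergence free, which means that $(1,H(z)) \in \Pi$.
\end{proof}

In Case II, apply the lemma to the rectifiable set that carries $\bG$. In Case I, apply it to the reduced boundary of $\{\chi_i = 1\}$ in spacetime. It shows that $(1,H)$ is orthogonal to the normal, that is, $\pl_t \chi_i + H \cdot \nabla \chi_i = 0$. This completes the proof of Theorem \ref{th:main}. \qed

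\section{Applications} \label{sec:apps}

\subsection{Prescribed initial data}

For an arbitrary cycle we do not need a framing of its normal bundle. We insert a dipole, in the sense of Brezis, Coron and Lieb \cite{BCL86}, along each face of a polyhedral approximation. The singularities on the edges have finite energy because $p < k+1$, and their degrees cancel.

\begin{proof}[Proof of Theorem \ref{th:data}]
We will construct admissible maps $u^j_0$ that converge to the given datum and satisfy
\[
\limsup_j E(u^j_0) \le \sigma_k \|\Gamma_0\|(\T^n)
\qquad \text{or} \qquad
\limsup_j E(u^j_0) \le |\nabla u_0|(\T^n)\,,
\]
respectively. Theorem \ref{th:existence} then provides the solutions. The lower bounds in Theorem \ref{th:main}(b),(c) at $t = 0$ identify $\mu_0$.

Put $\gamma := K_j^{-2}$, so that $\gamma^{k-p_j} \to 1$. We drop the index from $p$ and $K$. By the triangle inequality in $L^p$,
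\[
E(u)^{1/p} \le \|\nabla u\|_p + K \big\| \sqrt{F(u)} \big\|_p + \delta_j |\T^n|^{1/p}\,.
\]

\textsc{Case I.} Let $u^j_0$ be the mollification of $u_0$ at scale $\gamma$. Then $|\nabla u^j_0| \le C/\gamma$, and so
\begin{gather*}
\int |\nabla u^j_0|^p \le (C/\gamma)^{p-1} |\nabla u_0|(\T^n)\,, \\
K^p \int F(u^j_0)^{p/2} \le C K^p \|u^j_0 - u_0\|_1 = O(K^p \gamma) \to 0\,.
\end{gather*}
This gives the required bound.

\smallskip

\textsc{Case II.} Every integral cycle is a limit of integral polyhedral cycles, weakly and with convergence of the masses. This is Federer's approximation theorem \cite[4.2.20, 4.2.21]{Fed69}, whose proof applies on a flat torus. By a diagonal argument, it is enough to treat $\Gamma_0 = \sum_\Delta \theta_\Delta [\Delta]$, with an arbitrarily small error in the energy. Here the $\Delta$ are finitely many oriented $m$-simplices of a simplicial complex, and the $\theta_\Delta$ are positive integers.

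Inverse stereographic projection $\R^k \to \Sph^k$, with infinity sent to $a$, has $k$-energy $\sigma_k$. Compose it with a map that collapses a small cap around $a$ and has Lipschitz constant close to $1$. The result is constant outside a ball. Rescale it and place $\theta_\Delta$ copies side by side. For any $\eta > 0$, this gives a Lipschitz map $b_\Delta \colon \R^k \to \Sph^k$ of degree $\theta_\Delta$, equal to $a$ outside $B_1$, with
\[
\int |\nabla b_\Delta|^k \le \sigma_k \theta_\Delta + \eta\,.
\]

Near $\Delta$, use positively oriented orthonormal coordinates $(x',x'') \in \R^m \times \R^k$ with $\Delta \subset \{x'' = 0\}$. Let $\ell(x') := \dist(x',\pl \Delta)$. For small $\gamma$, the sets
\[
U_\Delta := \{ (x',x'') : x' \in \Delta\,, \ |x''| < \gamma \ell(x') \}
\]
are pairwise disjoint. Define
\[
u^j_0 := b_\Delta \Big( \frac{x''}{\gamma \ell(x')} \Big) \quad \text{in } U_\Delta\,, \qquad u^j_0 := a \quad \text{elsewhere.}
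\]
This map is locally Lipschitz away from the $(m-1)$-skeleton. Since $|\nabla \ell| \le 1$,
\[
\int_{U_\Delta} |\nabla u^j_0|^p \le (1+\gamma^2)^{p/2} \int_{B_1} |\nabla b_\Delta|^p \int_\Delta (\gamma \ell)^{k-p} \, dx'\,.
\]
The right-hand side is finite because $p - k < 1$, so $u^j_0 \in W^{1,p}$. Its limit as $j \to \infty$ is at most $(\sigma_k \theta_\Delta + \eta) \cH^m(\Delta)$. Also $K^p \int F(u^j_0)^{p/2} = O(K^p \gamma^k) \to 0$. This proves the energy bound.

Finally, let $\alpha$ be any smooth $k$-form on $\Sph^k$ and write $b_\Delta^* \alpha = g_\Delta(\zeta) \, d\zeta$, so that $\int g_\Delta = \theta_\Delta \int \alpha$. Let $\Delta_\xi$ denote the graph $x'' = \ell(x') \xi$ over $\Delta$. The coarea formula gives
\[
(u^j_0)^* \alpha = \sum_\Delta \int_{B_1} g_\Delta(\zeta) \, [\Delta_{\gamma \zeta}] \, d\zeta\,.
\]
Each $\Delta_\xi$ has the same boundary as $\Delta$. So the boundary of this current is $(\int \alpha) \pl \Gamma_0 = 0$, and $u^j_0$ is admissible. The same formula shows that $(u^j_0)^* \alpha \wto (\int \alpha) \Gamma_0$.
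\end{proof}

\subsection{Smooth flows}

As long as a classical solution exists, the limit coincides with it and no energy is lost. The proof uses the squared distance function, as in \cite{AS96, JS99}.

\begin{corollary}
\label{cor:smooth}
In Case II of Theorem \ref{th:main}, let $(M_t)_{0 \le t < t_*}$ be a smooth mean curvature flow of closed, oriented, embedded $m$-dimensional submanifolds. If $\Gamma_0 = [M_0]$ and $\mu_0 = \sigma_k \cH^m \res M_0$, then
\[
\Gamma_t = [M_t] \quad \text{and} \quad \mu_t = \sigma_k \cH^m \res M_t \qquad \text{for } 0 \le t < t_*\,.
\]
\end{corollary}

\begin{proof}
We work on a compact subinterval of $[0,t_*)$, and constants may depend on it. Let $\varphi$ be smooth, equal to $\frac12 \dist^2(x,M_t)$ near $M_t$, and positive elsewhere. Let $x = y + s\nu$ be close to $M_t$, with $y \in M_t$ and $\nu$ a unit normal at $y$.

At $x$, the Hessian of $\varphi$ has the eigenvalue $1$ with multiplicity $k$. Its other eigenvalues are $-s \kappa_i/(1 - s \kappa_i)$, where $\kappa_i$ are the principal curvatures in the direction $\nu$. Also $\pl_t \varphi = -s \sum_i \kappa_i$. For any orthogonal projection $P$ of rank $m$, the quantity $P : \nabla^2 \varphi$ is at least the sum of the $m$ smallest eigenvalues. Hence
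\[
\pl_t \varphi - P : \nabla^2 \varphi \le C \varphi
\]
near $M_t$, and so everywhere. By \eqref{eq:Brakke}, \eqref{eq:first-variation} and Gronwall's lemma, $\int \varphi_t \, d\mu_t = 0$. Thus $\mu_t$ is supported in $M_t$.

The cycle $\bG$ is then supported in the spacetime track of $M_t$. The constancy theorem and continuity at $t = 0$ give $\Gamma_t = [M_t]$, and therefore $\mu_t \ge \sigma_k \cH^m \res M_t$. Testing \eqref{eq:first-variation} with normal fields shows that $H$ is the mean curvature of $M_t$. So \eqref{eq:Brakke} with $\varphi \equiv 1$ gives
\[
\mu_t(\T^n) \le \sigma_k \cH^m(M_0) - \sigma_k \int_0^t \!\! \int_{M_\tau} |H|^2 \, d\cH^m d\tau = \sigma_k \cH^m(M_t)\,,
\]
and equality of the measures follows.
\end{proof}

\appendix

\section{Two facts from geometric measure theory}

The first fact converts parabolic density bounds into bounds on time slices.

\begin{lemma}
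\label{lem:slicing}
Let $\lambda$ be a Radon measure on an open set $U \subset \R \times \R^n$, and let $q, \eta > 0$. Let $W \subset U$ be a set of points at which $\limsup_{r \to 0} r^{-q-2} \lambda(Q_r(z)) > \eta$. Then its time slices satisfy
\[
\int^* \cH^q(W_t) \, dt \le C(q) \, \eta^{-1} \lambda(U)\,.
\]
\end{lemma}

\begin{proof}
For each $i$, Vitali's lemma in the parabolic metric gives disjoint cylinders $Q_{r_l}(z_l) \subset U$ with $r_l < 1/i$ and $\eta r_l^{q+2} < \lambda(Q_{r_l}(z_l))$, such that the $Q_{5r_l}(z_l)$ cover $W$. Let $g_i(t)$ be the sum of $r_l^q$ over those $l$ for which $|t-t_l| < 25 r_l^2$. Then $\int g_i \le 50 \lambda(U)/\eta$ and $\cH^q(W_t) \le C(q) \liminf_i g_i(t)$. Fatou's lemma finishes the proof.
\end{proof}

The second fact is due to Arroyo-Rabasa, De Philippis, Hirsch and Rindler. It extends the rectifiability theorems of Allard and of Ambrosio and Soner \cite{AS97}.

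\begin{theorem}[{\cite[Prop.~3.1]{ADHR19}}]
\label{th:ADHR}
Let $\mathsf T$ be a matrix-valued Radon measure on an open subset of $\R^n$ whose row-wise divergence is a Radon measure. Suppose that the matrix $P = d\mathsf T / d|\mathsf T|$ has rank at least $l$ at $|\mathsf T|$-a.e.\ point. Then $|\mathsf T| \ll \cH^l$. Moreover, the restriction of $|\mathsf T|$ to the set where its upper $l$-density is positive is an $l$-rectifiable measure, and at a.e.\ point of this set its tangent space is $(\ker P)^\perp$.
\end{theorem}

\begin{thebibliography}{ADHR19}

\bibitem[ABO03]{ABO03} G. Alberti, S. Baldo and G. Orlandi, \emph{Functions with prescribed singularities}, J. Eur. Math. Soc. \textbf{5} (2003), 275--311.

\bibitem[AS96]{AS96} L. Ambrosio and H. M. Soner, \emph{Level set approach to mean curvature flow in arbitrary codimension}, J. Differential Geom. \textbf{43} (1996), 693--737.

\bibitem[AS97]{AS97} L. Ambrosio and H. M. Soner, \emph{A measure theoretic approach to higher codimension mean curvature flows}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{25} (1997), 27--49.

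\bibitem[ADHR19]{ADHR19} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. \textbf{29} (2019), 639--658.

\bibitem[BG13]{BG13} A. Banerjee and N. Garofalo, \emph{Gradient bounds and monotonicity of the energy for some nonlinear singular diffusion equations}, Indiana Univ. Math. J. \textbf{62} (2013), 699--736.

\bibitem[Bet25]{Bet25} F. Bethuel, \emph{Asymptotics for two-dimensional vectorial Allen--Cahn systems}, Acta Math. \textbf{234} (2025).

\bibitem[BOS06]{BOS06} F. Bethuel, G. Orlandi and D. Smets, \emph{Convergence of the parabolic Ginzburg--Landau equation to motion by mean curvature}, Ann. of Math. \textbf{163} (2006), 37--163.

\bibitem[Bra78]{Bra78} K. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.

\bibitem[BCL86]{BCL86} H. Brezis, J.-M. Coron and E. Lieb, \emph{Harmonic maps with defects}, Comm. Math. Phys. \textbf{107} (1986), 649--705.

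\bibitem[CLMS93]{CLMS93} R. Coifman, P.-L. Lions, Y. Meyer and S. Semmes, \emph{Compensated compactness and Hardy spaces}, J. Math. Pures Appl. \textbf{72} (1993), 247--286.

\bibitem[Dac08]{Dac08} B. Dacorogna, \emph{Direct methods in the calculus of variations}, 2nd ed., Springer, 2008.

\bibitem[Eva91]{Eva91} L. C. Evans, \emph{Partial regularity for stationary harmonic maps into spheres}, Arch. Rational Mech. Anal. \textbf{116} (1991), 101--113.

\bibitem[Fed69]{Fed69} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[FM24]{FM24} J. Fischer and A. Marveggio, \emph{Quantitative convergence of the vectorial Allen--Cahn equation towards multiphase mean curvature flow}, Ann. Inst. H. Poincar\'e C \textbf{41} (2024), 1117--1178.

\bibitem[H\'el90]{Hel90} F. H\'elein, \emph{R\'egularit\'e des applications faiblement harmoniques entre une surface et une sph\`ere}, C. R. Acad. Sci. Paris S\'er. I \textbf{311} (1990), 519--524.

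\bibitem[HM23]{HM23} E. Hupp and M. Mi\'skiewicz, \emph{A new $p$-harmonic map flow with Struwe monotonicity}, arXiv:2308.16096.

\bibitem[Ilm93]{Ilm93} T. Ilmanen, \emph{Convergence of the Allen--Cahn equation to Brakke's motion by mean curvature}, J. Differential Geom. \textbf{38} (1993), 417--461.

\bibitem[Ilm94]{Ilm94} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. \textbf{108} (1994), no.~520.

\bibitem[JS99]{JS99} R. L. Jerrard and H. M. Soner, \emph{Scaling limits and regularity results for a class of Ginzburg--Landau systems}, Ann. Inst. H. Poincar\'e C \textbf{16} (1999), 423--466.

\bibitem[KT17]{KT17} L. Kim and Y. Tonegawa, \emph{On the mean curvature flow of grain boundaries}, Ann. Inst. Fourier \textbf{67} (2017), 43--142.

\bibitem[LS18]{LS18} T. Laux and T. Simon, \emph{Convergence of the Allen--Cahn equation to multiphase mean curvature flow}, Comm. Pure Appl. Math. \textbf{71} (2018), 1597--1647.

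\bibitem[LSSW26]{LSSW26} F.-H. Lin, A. Segatti, Y. Sire and C. Wang, \emph{Heat flow of harmonic maps into CAT(0)-spaces}, arXiv:2601.18046.

\bibitem[LW02]{LW02} F.-H. Lin and C. Wang, \emph{Harmonic and quasi-harmonic spheres, Part III. Rectifiability of the parabolic defect measure and generalized varifold flows}, Ann. Inst. H. Poincar\'e C \textbf{19} (2002), 209--259.

\bibitem[MR08]{MR08} L. Mugnai and M. R\"oger, \emph{The Allen--Cahn action functional in higher dimensions}, Interfaces Free Bound. \textbf{10} (2008), 45--78.

\bibitem[NVV19]{NVV19} A. Naber, D. Valtorta and G. Veronelli, \emph{Quantitative regularity for $p$-harmonic maps}, Comm. Anal. Geom. \textbf{27} (2019), 111--159.

\bibitem[PPS24]{PPS24} D. Parise, A. Pigati and D. Stern, \emph{The parabolic $U(1)$-Higgs equations and codimension-two mean curvature flows}, Geom. Funct. Anal. \textbf{34} (2024), 1171--1225.

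\bibitem[SU81]{SU81} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. \textbf{113} (1981), 1--24.

\bibitem[SW20]{SW20} F. Schulze and B. White, \emph{A local regularity theorem for mean curvature flow with triple edges}, J. Reine Angew. Math. \textbf{758} (2020), 281--305.

\bibitem[Str88]{Str88} M. Struwe, \emph{On the evolution of harmonic maps in higher dimensions}, J. Differential Geom. \textbf{28} (1988), 485--502.

\bibitem[ST24]{ST24} S. Stuvard and Y. Tonegawa, \emph{On the existence of canonical multi-phase Brakke flows}, Adv. Calc. Var. \textbf{17} (2024), 33--78.

\bibitem[Ton03]{Ton03} Y. Tonegawa, \emph{Integrality of varifolds in the singular limit of reaction-diffusion equations}, Hiroshima Math. J. \textbf{33} (2003), 323--341.

\bibitem[TW95]{TW95} T. Toro and C. Wang, \emph{Compactness properties of weakly $p$-harmonic maps into homogeneous spaces}, Indiana Univ. Math. J. \textbf{44} (1995), 87--113.

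\bibitem[Whi88]{Whi88} B. White, \emph{Homotopy classes in Sobolev spaces and the existence of energy minimizing maps}, Acta Math. \textbf{160} (1988), 1--17.

\end{thebibliography}

\end{document}
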